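\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,a4wide,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\dist}{{\rm dist}}
\newcommand{\id}{{\rm id}}
\newcommand{\dbar}{\overline\partial}
\newcommand{\ddbar}{\partial\overline\partial}
\newcommand{\Cc}{\mathscr C}
\newcommand{\Ec}{\mathscr E}
\newcommand{\Fc}{\mathscr F}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Uc}{\mathscr U}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}

\title[Expansion rates and hyperbolic entropy]{Expansion rates and hyperbolic entropy for singular holomorphic foliations in arbitrary dimension}
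\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a generic holomorphic foliation by curves of degree $d\geq2$ on $\P^n$ has hyperbolic entropy exactly $2n$. Along almost every geodesic ray, the expansion rate of its holonomy cocycle is at most $1/2$, whatever $n$ and $d$ are. Both results extend to projective manifolds. We also show that, unlike on surfaces, the holonomy does expand: for most foliations of large degree in high dimension, the mean expansion rate is positive on every leaf.
\end{abstract}

\maketitle

\noindent{\bf Classification AMS 2020:} Primary: 37F75; Secondary: 37B40, 32A25, 32U05.

\section{Introduction}

When the leaves of a foliation are hyperbolic Riemann surfaces, the Poincar\'e length provides a canonical time. Two quantities measure how fast leaves separate in this time: the expansion rate of the holonomy along geodesic rays, introduced by Nguy\^en \cite{N0}, and the hyperbolic entropy of Dinh, Nguy\^en and Sibony \cite{DNS1}. This article studies both for singular holomorphic foliations in arbitrary dimension.

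We first recall the definitions. Let $\Fc$ be a holomorphic foliation by curves on a projective manifold $X$ of dimension $n\geq2$, with finite singular set $E$. Let $T_\Fc$ be its tangent line bundle and $K_\Fc$ the dual bundle. A singular point is {\it linearizable} if, in some coordinates centered there, $\Fc$ is generated by $\sum\lambda_jz_j\,\partial/\partial z_j$ with all $\lambda_j\neq0$. It is {\it hyperbolic} if moreover $\lambda_j/\lambda_k\notin\R$ for $j\neq k$.

The unit disc $\D$ carries the Poincar\'e metric $g_P$ of curvature $-1$, with distance $\dist_P$. Write $|\xi|_P:=\dist_P(0,\xi)$. Let $\D(\xi,R)$ be the Poincar\'e disc of center $\xi$ and radius $R$, and let $r_R$ be the Euclidean radius of $\D_R:=\D(0,R)$. Suppose that the leaf $L_x$ through $x\in X\setminus E$ is hyperbolic, and let $\phi_x:\D\to L_x$ be a universal covering with $\phi_x(0)=x$. The unit-speed geodesic rays from $x$ are $\gamma_{x,\theta}(R):=\phi_x(r_Re^{2\pi i\theta})$, $\theta\in[0,1)$. Norms and distances on $X$ refer to a Hermitian metric, whose choice does not affect the results.

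\begin{definition}\rm
Let $\Hc(\gamma_{x,\theta},R)$ be the derivative of the holonomy along $\gamma_{x,\theta}|_{[0,R]}$, acting on the normal bundle. The {\it expansion rate} of the holonomy cocycle is
$$\Ec(x,\theta,R):=\frac1R\log\|\Hc(\gamma_{x,\theta},R)\|.$$
The {\it Bowen distance} at time $R$ is
$$\dist_R(x,y):=\inf_{\alpha\in\R}\ \sup_{\xi\in\D_R}\dist\big(\phi_x(\xi),\phi_y(e^{i\alpha}\xi)\big).$$
Let $N(R,\epsilon)$ be the largest cardinality of a subset of $X\setminus E$ which is $\epsilon$-separated for $\dist_R$. The {\it hyperbolic entropy} is
$$h(\Fc):=\sup_{\epsilon>0}\ \limsup_{R\to\infty}\frac1R\log N(R,\epsilon).$$
\end{definition}

The cocycles studied in \cite{N0} satisfy uniform growth conditions, which singular points destroy. Question 3 of that article asks about the holonomy cocycle of a singular foliation. On surfaces, Nguy\^en \cite{N1,N2} later constructed its Lyapunov exponent and found the value $-(d+2)/(d-1)$ for a generic foliation of degree $d$ on $\P^2$.

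Dinh, Nguy\^en and Sibony \cite{DNS2} proved that $h(\Fc)$ is finite for Brody hyperbolic foliations with linearizable singularities on surfaces, and they conjectured finiteness in any dimension. Bacher \cite{Bacher} extended their theorem to non-degenerate singularities on surfaces. The bound obtained in \cite{DNS2} depends on the eigenvalues $\lambda_j$ already for the local model. Our main result shows that the true bounds are universal.

\begin{theorem}[Main Theorem]\label{T:main}
Let $\Fc$ be a holomorphic foliation by curves with linearizable singularities on a projective manifold $X$ of dimension $n\geq2$. Assume that $K_\Fc$ is ample and that $H^1(X,K_\Fc)=0$. Then all leaves are hyperbolic and the following properties hold.
\begin{itemize}
\item[(i)] For Lebesgue almost every $x\in X$,
$$\limsup_{R\to\infty}\Ec(x,\theta,R)\leq\frac12\qquad\text{for almost every }\theta\in[0,1).$$
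For the same points $x$,
$$\limsup_{R\to\infty}\frac1R\log\int_0^1\|\Hc(\gamma_{x,\theta},R)\|^2d\theta\leq1,\qquad \limsup_{R\to\infty}\ \max_\theta\Ec(x,\theta,R)\leq1.$$
\item[(ii)] $h(\Fc)\leq2n$.
\item[(iii)] If $E\neq\varnothing$ and all singular points are hyperbolic, then $h(\Fc)=2n$.
\end{itemize}
\end{theorem}

By Serre's vanishing theorem, the conditions on $K_\Fc$ hold whenever it is a high power of an ample bundle. A foliation of degree $d$ on $\P^n$ has $K_\Fc=\mathcal O(d-1)$ and $E\neq\varnothing$. Gehlawat and Nguy\^en \cite{GN} proved that almost every such foliation has only linearizable hyperbolic singularities. Hence we obtain the following

\begin{corollary}
Let $n\geq2$ and $d\geq2$. Lebesgue almost every foliation by curves of degree $d$ on $\P^n$ has hyperbolic entropy $2n$ and satisfies Theorem \ref{T:main} (i).
\end{corollary}

In view of \cite{N2}, one might expect that the bound $1/2$ can be replaced by $0$. This is false. Represent foliations of degree $d$ on $\P^n$ by homogeneous vector fields $Z$ of degree $d$ on $\C^{n+1}$. We use the unitarily invariant complex Gaussian measure for which $Z_j(x)$ and $Z_k(y)$ have covariance $\delta_{jk}\langle x,y\rangle^d$.

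\begin{theorem}\label{T:positive}
There are absolute constants $c>0$ and $d_0$ with the following property. For $d\geq d_0$ there are open sets of foliations of degree $d$ on $\P^n$ with hyperbolic leaves, whose probability tends to $1$ as $n\to\infty$, in which
$$\liminf_{R\to\infty}\int_0^1\Ec(x,\theta,R)\,d\theta\geq\frac{c}{(\log d)^2}\qquad\text{for every }x\in\P^n\setminus E.$$
\end{theorem}

Let us describe the proof of the Main Theorem. When $n\geq3$ the holonomy is not conformal and may expand, so neither one-variable distortion theorems nor contraction are available. We use the positivity of $K_\Fc$ instead.

By a theorem of Ilyashenko \cite{Il}, the universal coverings of the leaves form Stein families. Brunella \cite{Brunella} used this point of view to study the variation of the Poincar\'e metric. We consider a Bergman kernel on the leaves with a very small weight. Its curvature is a positive closed current of bounded mass, and it dominates the square of the holonomy integrated over $\D_R$. This is a form of Berndtsson's curvature inequality \cite{Be1,Be2} (see also \cite{MY}), and we derive it from optimal $L^2$ extension by the method of Guan and Zhou \cite{GZ}. Part (i) follows.

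For Part (ii) we record the holonomy maps over $\D_R$ in one holomorphic graph and apply Lelong's volume bound, as Gromov \cite{Gromov} did for holomorphic maps. To pass from holonomy to uniformization we project one leaf onto another and solve a Beltrami equation, following \cite{DNS1,DNS2}. We need a version of this step with almost no loss of time.

For Part (iii) we work very near a singular point, where a leaf looks like a convex polygon with $n$ sides. If two nearby points stay Bowen-close for too long, a limit produces a holomorphic function on the polygon which is constant on each side. This forces their displacement to vanish.

Section \ref{S:prep} contains the local estimates. Sections \ref{S:energy}, \ref{S:upper} and \ref{S:lower} prove the three parts of the Main Theorem. Section \ref{S:last} proves Theorem \ref{T:positive} and ends with some questions.

\section{Preparatory results}\label{S:prep}

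\noindent{\bf Standing Hypothesis.} Until the end of Section \ref{S:lower}, $\Fc$ is as in Theorem \ref{T:main}.

\smallskip
We fix a small parameter $\kappa>0$, which will tend to $0$ at the end. The time $R$ is always large in terms of $\kappa$. Constants written $C,c,C_1,c_1,\ldots$ depend only on $\Fc$. The constants implicit in $\lesssim$, $\approx$ and $O(\cdot)$ may also depend on $\kappa$. Euclidean area on $\D$ is denoted by $dA$, so that $dA\approx e^{-2|\xi|_P}g_P$.

\subsection{Singular boxes and the Poincar\'e metric}

Since $K_\Fc$ is ample, there is a metric $g_\Fc=|\cdot|_\Fc^2$ on $T_\Fc$ such that $i\ddbar\log|\cdot|_\Fc^2$ is the pull-back of a K\"ahler form $\omega$. We use $\omega$ as the metric on $X$.

At each singular point choose linearizing coordinates on a neighborhood of the closed unit polydisc, these neighborhoods being disjoint. With $\Lambda:={\rm diag}(\lambda_j)$, the leaves there are parametrized by $t\mapsto e^{t\Lambda}z$, and $g_\Fc\approx|dt|^2$. Put $s_j:=-\log|z_j|$. Let $U_k$ be the union over all singular points of the sets $\{\min_js_j>k\}$, and let $X_k:=X\setminus U_k$. The {\it depth} $s$ is defined as $\min_js_j$ on $U_1$ and as $1$ elsewhere.

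Assertion (i) below goes back to Glutsyuk \cite{Glutsyuk} and Lins Neto \cite{Neto}; see also \cite{DNS2}.

\begin{lemma}\label{L:P}
All leaves are hyperbolic, and the following properties hold.
\begin{itemize}
\item[(i)] $C^{-1}s^{-2}g_\Fc\leq g_P\leq Cs^{-2}g_\Fc$. In particular, along leaves $\omega\leq Cg_P$ and $\log s$ is Lipschitz.
\item[(ii)] If a leafwise path in $U_1$ of Poincar\'e length $l$ joins $z$ to $z'=e^{t\Lambda}z$, where $t$ is the integral of $dt$ along the path, then
$$s(z)+s(z')+|t|\lesssim\min\big(s(z),s(z')\big)\,e^{(1+\kappa)l}.$$
\item[(iii)] Each $z\in U_4\setminus E$ is joined to a point $e^{t\Lambda}z\in\partial U_4$, with $|t|\leq Cs(z)$, by a leafwise path in $\overline U_4$ of length at most $C\log s(z)$.
\item[(iv)] $\int_0^1s(\gamma_{x,\theta}(R))\,d\theta\leq C(s(x)+R)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The flow of a local generator through $z$ is defined for $|t|<cs(z)$. The Schwarz lemma gives the upper bound. Let $\ell_0\geq0$ be smooth on $X\setminus E$ and equal to $-\log\sum|z_j|^2$ near $E$. Put $\ell:=\ell_0+C$ and $g:=\ell^{-2}g_\Fc$. Along leaves,
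$$i\ddbar\log g=\omega-2\ell^{-1}i\ddbar\ell+2\ell^{-2}i\partial\ell\wedge\dbar\ell.$$
Near $E$ we have $-i\ddbar\ell\geq0$, so the right side is at least $2\ell^{-2}\big(\sum|\lambda_jz_j|^2/\sum|z_j|^2\big)\,i\,dt\wedge d\bar t$. Elsewhere it is at least $\omega/2$ if $C$ is large. Thus $g$ has curvature at most $-c$. The Ahlfors--Schwarz lemma gives hyperbolicity and the lower bound.

(ii) If $s(z)$ is large, then by (i) $\phi_z(\D_\rho)\subset U_1$ with $\rho$ large. On $\D_\rho$ each $s_j\circ\phi_z$ is positive harmonic or identically $+\infty$. By Harnack's inequality, $\log s$ is $(1+\kappa)$-Lipschitz for $g_P$ where $s$ is large enough. Hence $s\lesssim s(z)e^{(1+\kappa)l'}$ after length $l'$ along the path. Now integrate $|dt|$ using (i), and exchange the roles of $z$ and $z'$.

(iii) In the convex polygon $\{t:e^{t\Lambda}z\in U_4\}$, the function $s-4$ is comparable to the distance to the boundary. Go straight from $0$ to the nearest boundary point and use (i).

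(iv) We have $\ell_0=2s+O(1)$, and $i\ddbar\ell_0\leq Cg_P$ on leaves. Apply Jensen's formula.
\end{proof}

\subsection{A singular metric}

Let $\chi_1\geq0$ be continuous, equal to $1$ on $U_1$ and supported in $U_{1/2}$. Define
$$\omega_\kappa:=\omega+\chi_1\sum_j\Big(\frac s{s_j}\Big)^\kappa\ \frac{i\,dz_j\wedge d\bar z_j}{|z_j|^2s_j^2}.$$
We call $x$ {\it typical} if $L_x$ avoids the coordinate hyperplanes of $U_0$. The other points lie in a countable union of local hypersurfaces.

\begin{lemma}\label{L:u}
There are $c'>0$ and a continuous function $u=-c'\log s+O(1)$ on $X\setminus E$ such that $\omega+i\ddbar u\gtrsim\omega_\kappa$.
\end{lemma}

\begin{proof}
The functions $-\log s_j$ are plurisubharmonic (psh) on $U_0$. Hence so is $v:=\log\sum s_j^{-\kappa}$, and
$$i\ddbar v\geq\kappa\sum_j\frac{s_j^{-\kappa}}{\sum_ks_k^{-\kappa}}\ \frac{i\,dz_j\wedge d\bar z_j}{4|z_j|^2s_j^2}.$$
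Add a smooth function to $-\ell_0$ to get a function $v'$ with $v'<v$ on $U_{1/2}\setminus E$ and $v'>v$ on $\partial U_{1/4}$. Take for $u$ a small multiple of the function equal to $\max(v,v')$ on $U_{1/4}$ and to $v'$ elsewhere.
\end{proof}

For $v\in T_xX$ and $\xi\in\D$, let $\Hc_x(\xi)v$ be the normal vector at $\phi_x(\xi)$ obtained from $v$ by holonomy along $\phi_x([0,\xi])$. Let $\|\cdot\|$ and $\|\cdot\|_\kappa$ be the quotient norms on the normal bundle induced by $\omega$ and $\omega_\kappa$. If $x$ is typical and $\phi_x(\xi)\in X_5$, then
\begin{equation}\label{e:local}
\|\Hc_x(\xi)v\|^2\lesssim\int_{\D(\xi,1)}\|\Hc_xv\|_\kappa^2\,g_P.
\end{equation}
If moreover $\phi_x(\xi)\in U_2$, the left side may be replaced by $\|\Hc_x(\xi)v\|_\kappa^2$, because $e^{t\Lambda}$ distorts $\omega_\kappa$ by a bounded factor for small $t$.

\subsection{Transversals}\label{SS:trans}

Let $\chi_2\geq0$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty]$. On $U_1\setminus E$ put
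$$q_j:=\prod_{k\neq j}\chi_2(s_j/s_k),\qquad p_j:=q_j\Big/\sum_kq_k,$$
with $q_j:=0$ where $z_j=0$. The $p_j$ form a smooth partition of unity, and $|dp_j|\leq C|dt|/s$ along leaves. We call the index $j$ {\it active} at $z$ if $s_j(z)\leq2s(z)$. If $j$ is not active at $z$, then $p_j=0$ near $z$.

For $y$ near $z\in U_1\setminus E$, consider the vector $\big(\sum_jp_j(z)\lambda_j^{-1}\log(y_j/z_j)\big)\Lambda z$, tangent to the leaf at $z$. In a regular flow box with leaf coordinate $\zeta$, consider $(\zeta(y)-\zeta(z))\,\partial/\partial\zeta$. Glue these expressions by a partition of unity in $z$, keeping the first one on $U_2$. The zero set in $y$ is a germ of complex hypersurface $\Sigma_z$ through $z$, transverse to $\Fc$ and smooth in $z$. Thus
\begin{equation}\label{e:Sigma}
\Sigma_z=\Big\{y:\ \sum_jp_j(z)\lambda_j^{-1}\log(y_j/z_j)=0\Big\}\qquad\text{for }z\in U_2\setminus E.
\end{equation}

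For $z\in X_5$ these transversals have uniform size and uniform angle with the leaves. This has two consequences.
\begin{itemize}
\item The projection of a plaque along the $\Sigma_z$ onto a plaque at distance $\delta$ is $O(\delta)$-close to the identity in the $\Cc^1$ norm.
\item The length of a vector tangent to $\Sigma_z$ is comparable to the length of its normal class. On $U_2$ this also holds for $\omega_\kappa$, since $\Lambda z$ has bounded $\omega_\kappa$-length.
\end{itemize}

\subsection{Charts}\label{SS:charts}

We use two kinds of holomorphic maps $f:\D^n\to X\setminus E$. The {\it charts of the first kind} form a fixed finite family of coordinate polydiscs, relatively compact in open subsets of $X\setminus E$ where $T_\Fc$ is trivial, such that the sets $f(\frac12\D^n)$ cover $X_4$.

A {\it chart of the second kind} takes values in $U_2$, and each of its components has one of the forms
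$$f_j(w)=a_je^{L_jw_j}\quad\big(0<|a_j|\leq e^{-4},\ L_j=-\tfrac12\log|a_j|\big),\qquad f_j(w)=\exp(-e^{4R})\,w_j.$$
We require that some component has the first form with $L_j\leq e^{2R}$. By a dyadic decomposition in each $s_j$, the set $U_4\cap\{s\leq e^{2R}\}$ is covered by $O(R^n)$ sets $f(\frac12\D^n)$.

On all charts, $\log s\circ f$ has uniformly bounded oscillation. A pair $(f,w^0)$ with $w^0\in\frac12\D^n$ is {\it admissible} if $f$ is of the first kind and $f(w^0)\in X_4$, or $f$ is of the second kind and $f(w^0)\in U_4$.

\section{Energy of the holonomy and proof of the first part of the Main Theorem}\label{S:energy}

For typical $x$ and $v\in T_xX$ define the Hermitian forms
$$I_R(x,v):=\int_{\D_R}\|\Hc_x(\xi)v\|_\kappa^2\,dA,\qquad J(x,v):=\int_\D\|\Hc_x(\xi)v\|_\kappa^2\,e^{-2\kappa|\xi|_P}dA.$$
We identify them with $(1,1)$-forms. Let $\beta$ denote the standard K\"ahler form of a Euclidean space. The following estimate is used in all three parts of the Main Theorem.

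\begin{proposition}\label{P:energy}
Uniformly in the chart $f$,
$$\int_{\frac34\D^n}(\beta+e^{-\kappa R}f^*I_R)^n\lesssim1\qquad\text{and}\qquad\int_{\frac34\D^n}f^*J\wedge\beta^{n-1}\lesssim1.$$
\end{proposition}

\subsection{Stein families of leaves}

We need two known results.

\begin{theorem}[Ilyashenko \cite{Il}; see {\cite[Section 2.3]{Brunella}}]\label{T:Il}
Let $T$ be an embedded polydisc transverse to a nonsingular holomorphic foliation by curves on a Stein manifold $M$. The universal coverings of the leaves, based at the points of $T$, form a Stein manifold. It has a holomorphic submersion onto $T$, a holomorphic section given by the base points, and a locally biholomorphic map to $M$ which restricts to the covering map on each fiber.
\end{theorem}

\begin{theorem}[B\l ocki \cite{Blocki}, Guan--Zhou \cite{GZ}]\label{T:OT}
Let $y:\Uc\to\{|y|<\delta\}$ be a holomorphic submersion of a Stein surface, and let $\psi$ be psh on $\Uc$. Every holomorphic $1$-form on the fiber $\Uc_0$ which is square integrable for $e^{-\psi}$ extends to a holomorphic relative $1$-form $F$ with
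$$\mathop{\rm mean}_{|y|<\delta}\int_{\Uc_y}|F|^2e^{-\psi}\leq\int_{\Uc_0}|F|^2e^{-\psi}.$$
\end{theorem}

Let $Z_i=g_{ij}Z_j$ be local generators of $T_\Fc$. The restrictions of the forms $d\log g_{ij}$ to $T_\Fc$ define a class in $H^1(X,K_\Fc)=0$. So there are holomorphic functions $h_i$ such that the vector fields $\tau_iZ_i+h_i\tau_i^2\,\partial/\partial\tau_i$ glue to a vector field $\widehat Z$ on the total space of $T_\Fc$. Here $\tau_i$ is the fiber coordinate defined by $Z_i$.

Let $Y$ be the set of nonzero vectors of $T_\Fc$ over $X\setminus E$. Along a leaf of $\Fc$ the equation for $\tau_i$ is linear, so each orbit of $\widehat Z$ in $Y$ covers a leaf. If $p\in Y$ lies over $x$, the time of $\widehat Z$ is a function $t$ on $\D$ with $t'\neq0$, and the orbit of $p$ is $\xi\mapsto\phi_x'(\xi)/t'(\xi)$.

Since $K_\Fc$ is ample, generators of the ring $\bigoplus_mH^0(X,K_\Fc^m)$ embed the complement of the zero section of $T_\Fc$ as a closed submanifold of some $\C^M\setminus\{0\}$. The field $\widehat Z$ is a derivation of degree one of this ring. Hence it extends to a polynomial vector field on $\C^M$ vanishing at $0$.

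Apply Theorem \ref{T:Il} to $\widehat Z+\partial/\partial t$ on $\C^M\times\C$, with $T\subset\{t=0\}$. Pull back the resulting family by a small holomorphic disc $y\mapsto p(y)\in Y$. We get a Stein surface $\Uc$ with local coordinates $(y,t)$ and a holomorphic map $\Uc\to Y$. The fiber $\Uc_y$ is the universal covering of the orbit of $p(y)$.

\subsection{A weighted Bergman kernel}

Put $\epsilon:=e^{-\kappa R}$ and $\varrho:=\log|\cdot|_\Fc^2+u$. By Lemma \ref{L:u}, $\varrho$ is psh on $Y$. For $p\in Y$, consider holomorphic functions $F$ on the universal covering $\D$ of its orbit, and define
$$B(p):=\sup\Big\{|F(0)|^2:\ \int_\D|F|^2e^{-\epsilon\varrho}|t'|^2dA=1\Big\}.$$

\begin{lemma}\label{L:Bergman}
We have $\log B(p)=(1+\epsilon)\log|p|_\Fc^2-2\log s(x)+\epsilon u(x)+O(1)$. The extremal function $F$ satisfies $|F|^2e^{-\epsilon\varrho}|t'|^2\approx1$ on $\D_R$.
\end{lemma}

\begin{proof}
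Put $b:=\log|\phi_x'|_\Fc^2+u\circ\phi_x$ and $\varpi:=e^{-\epsilon(b-b(0))}$. With $G:=F\cdot(t')^{1+\epsilon}$, the integral defining $B$ equals $e^{-\epsilon b(0)}\int|G|^2\varpi\,dA$. By Lemma \ref{L:P} (i), $|\phi_x'|_\Fc\approx(s\circ\phi_x)e^{|\xi|_P}$, and so $|b-b(0)|\lesssim1+|\xi|_P$. Hence $\varpi\approx1$ on $\D_R$. For each fixed $q<\infty$ we also get $\|1-\varpi\|_{L^q}\lesssim\epsilon$ and $\|1/\varpi\|_{L^q}\lesssim1$.

Let $k$ be the reproducing kernel at $0$ for the weight $\varpi$. Since $|t'(0)|=|\phi_x'(0)|_\Fc/|p|_\Fc$, both assertions follow once we show that $|\pi k-1|\leq1/2$ on $\D_R$.

By the mean value inequality, evaluation at $0$ has bounded norm on the weighted Bergman space. So $\int|k|^2\varpi\,dA\lesssim1$, and H\"older's inequality gives $\|k\|_{L^{3/2}}\lesssim1$. Let $P$ be the unweighted Bergman projection, which is bounded on $L^q$ for $1<q<\infty$. The reproducing property says that $P(\varpi k)=1/\pi$. With $QG:=P((1-\varpi)G)$, this reads $k=1/\pi+Qk$. Hence, for every $m$,
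$$k=\sum_{j<m}Q^j(1/\pi)+Q^mk.$$
The operator $Q:L^q\to L^{q'}$ has norm $O(\epsilon)$ for fixed $1<q'<q<\infty$. Take $m:=\lceil3/\kappa\rceil$. The terms with $1\leq j<m$ are $O(\epsilon)$ in $L^{4/\kappa}$, and the last term is $O(e^{-3R})$ in $L^{4/3}$. A holomorphic function is bounded on $\D_R$ by $O(e^{2R/q})$ times its $L^q$ norm. Therefore $k-1/\pi=O(e^{-\kappa R/2})$ on $\D_R$.
\end{proof}

\begin{lemma}\label{L:curvature}
Let $Z$ be a local generator of $T_\Fc$. Then $\log B(Z)$ is psh outside $E$, and $i\ddbar\log B(Z)\gtrsim\epsilon I_R$ in the sense of currents.
\end{lemma}

\begin{proof}
Upper semicontinuity follows from Montel's theorem and Fatou's lemma. In local coordinates consider the disc $p(y):=Z(x+yv)$, $|y|<\delta$, and the associated Stein surface $\Uc$.

Suppose first that $x$ is typical and that $v$ is transverse to $\Fc$. Near the central fiber, the pull-back of $\omega_\kappa$ to $\Uc$ is continuous and positive definite. On that fiber it is at least $\|\Hc_xv\|_\kappa^2\,i\,dy\wedge d\bar y$, by the definition of the quotient norm. Let $c''>0$ satisfy $\omega+i\ddbar u\geq2c''\omega_\kappa$. Let $\chi\geq0$ be any smooth function with compact support in $\Uc$ such that $\chi\leq c''\|\Hc_xv\|_\kappa^2$ on $\Uc_0$. Since $i\ddbar(|y|^2\chi)=\chi\,i\,dy\wedge d\bar y+O(|y|)$, the function
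$$\psi:=\epsilon(\varrho-|y|^2\chi)$$
is psh on $\{|y|<\delta\}$ for all small $\delta$.

Extend the extremal function $F_0$ of $p(0)$ to a function $F$, by applying Theorem \ref{T:OT} to $F_0\,dt$ with this weight. Put $\nu(y):=\int_{\Uc_y}|F\,dt|^2e^{-\epsilon\varrho}$. Then
$$\mathop{\rm mean}_{|y|<\delta}\Big(\nu(y)+\epsilon|y|^2\int_{\Uc_y}\chi|F\,dt|^2e^{-\epsilon\varrho}\Big)\leq1.$$
Near a compact part of $\Uc_0$, the coordinates $(y,t)$ give $\Uc$ a product structure. There $|F|^2$ is subharmonic in $y$ and $\chi e^{-\epsilon\varrho}$ is continuous. So the mean of the second term is at least $\frac12\epsilon\delta^2(a-o(1))$ as $\delta\to0$, where $a:=\int_{\Uc_0}\chi|F_0dt|^2e^{-\epsilon\varrho}$.

We have $B(p(y))\geq|F(y,0)|^2/\nu(y)$. The subharmonicity of $\log|F(y,0)|$ and the concavity of the logarithm give
\begin{equation}\label{e:mean}
\mathop{\rm mean}_{|y|<\delta}\log B(p(y))-\log B(p(0))\geq\tfrac12\epsilon\delta^2(a-o(1)).
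\end{equation}
With $\chi=0$, the argument applies to all $x$ and $v$ and shows that $\log B(Z)$ is psh. By Lemma \ref{L:Bergman}, the supremum of $a$ over all $\chi$ is $\gtrsim I_R(x,v)$.

For a subharmonic function of one variable, $2\delta^{-2}$ times the left side of \eqref{e:mean} converges at almost every center to the density of the absolutely continuous part of its derivative $\partial^2/\partial y\partial\bar y$. The singular part is nonnegative. Fubini's theorem on the lines parallel to $v$ completes the proof.
\end{proof}

\noindent{\bf End of the proof of Proposition \ref{P:energy}.}
Choose a generator $Z$ with $|Z|_\Fc\approx1$ on the image of $f$. By Lemma \ref{L:Bergman}, the psh function $|w|^2+\log B(Z(f(w)))$ has uniformly bounded oscillation. By Lemma \ref{L:curvature}, its complex Hessian dominates a fixed multiple of $\beta+e^{-\kappa R}f^*I_R$. Regularize by convolution, apply the Chern--Levine--Nirenberg inequality, and pass to the limit by Fatou's lemma. This gives the first estimate.

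In particular $\int f^*I_R\wedge\beta^{n-1}\lesssim e^{\kappa R}$. The second estimate follows, since $J\lesssim\sum_{R\in\N}e^{-2\kappa R}I_R$. \hfill$\square$

\medskip
\noindent{\bf Proof of assertion (i) of Theorem \ref{T:main}.}
By Proposition \ref{P:energy}, for almost every $x$ we have $J(x,v)<\infty$ for all $v$. Fix such $x$ and $v$, and put
$$M(\xi):=\int_\D e^{-4\dist_P(\xi,\zeta)}\|\Hc_x(\zeta)v\|_\kappa^2\,g_P(\zeta).$$
We claim that $\|\Hc_x(\xi)v\|^2\lesssim M(\xi)$. If $z:=\phi_x(\xi)\in X_4$, this is \eqref{e:local}.

Otherwise Lemma \ref{L:P} (iii) gives $\xi'$ within distance $C\log s(z)$ of $\xi$ such that $z':=\phi_x(\xi')=e^{t\Lambda}z\in\partial U_4$. Note that $s_j(z')\lesssim s_j(z)$. Let $v'$ be the representative of $\Hc_x(\xi')v$ of least $\omega_\kappa$-length. Then $e^{-t\Lambda}v'$ represents $\Hc_x(\xi)v$, and its $j$-th component has modulus
$$|z_j|\,|v_j'/z_j'|\lesssim e^{-s_j(z)}s_j(z)^2\,\|\Hc_x(\xi')v\|_\kappa\lesssim e^{-s(z)/2}\|\Hc_x(\xi')v\|_\kappa.$$
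Since $e^{-s}$ decays faster than any power of $s$, the claim follows from \eqref{e:local} at $\xi'$.

By Fubini's theorem, $\int Me^{-(2+2\kappa)|\xi|_P}g_P\lesssim J(x,v)$. Moreover, $M$ varies by a bounded factor on Poincar\'e discs of radius one. Hence
$$\sup_\xi e^{-(2+2\kappa)|\xi|_P}M(\xi)<\infty\qquad\text{and}\qquad\int_0^1\sum_{k\in\N}e^{-(1+2\kappa)k}M(r_ke^{2\pi i\theta})\,d\theta<\infty.$$
In particular, the series converges for almost every $\theta$. Let $v$ run through a basis, and let $\kappa\to0$ along a sequence. The three inequalities follow. \hfill$\square$

\section{Proof of the second part of the Main Theorem}\label{S:upper}

Fix an admissible pair $(f,w^0)$, and put $x:=f(w^0)$ and $\phi:=\phi_x$. Define
$$\Omega:=\overline\D_{(1-3\kappa)R},\qquad S(\xi):=e^{R-|\xi|_P},\qquad\eta(\xi):=e^{\kappa R}/S(\xi).$$
Note that $\eta\leq e^{-2\kappa R}$ on $\Omega$. All estimates below are uniform in $(f,w^0)$.

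\subsection{The holonomy graph}\label{SS:graph}

For $w$ very close to $w^0$ and $\xi\in\Omega$, let $\psi_w(\xi)\in\Sigma_{\phi(\xi)}$ be the point obtained from $f(w)$ by holonomy along $\phi([0,\xi])$. It is holomorphic in $w$. We continue it to a larger domain as follows.

Fix a small $c_1>0$ and a maximal subset $N$ of $\Omega\cap\phi^{-1}(X_4)$ which is $c_1$-separated for $\dist_P$. For $\xi\in N$ write $z:=\phi(\xi)$, $y:=\psi_w(\xi)$ and $S:=S(\xi)$. If $z\notin U_3$, put $h_\xi(w):=S(y-z)$, computed in a chart of the first kind. If $z\in U_3$, put
$$h_\xi(w):=\Big(S\,\frac{y_j-z_j}{b_j|\log b_j|}\Big)_{1\leq j\leq n},\qquad b_j:=\max(|z_j|,e^{-S}).$$
Finally put $h_*(w):=e^R(w-w^0)$ and ${\bf h}:=(h_*,(h_\xi)_{\xi\in N})$.

We attach a {\it predecessor} $\xi^-\in N\cup\{*\}$ to each $\xi\in\Omega$. Consider the points of $[0,\xi]\cap\phi^{-1}(X_4)$ at distance at least $2c_1$ from $\xi$. If there are any, choose $\xi^-\in N$ within $c_1$ of the last one. Then $|\xi^-|_P<|\xi|_P$, and we set
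$$(z^0,y^0,S_0):=(\phi(\xi^-),\psi_w(\xi^-),S(\xi^-)).$$
If there are none, set $\xi^-:=*$ and $(z^0,y^0,S_0):=(x,f(w),e^R)$.

Join $z^0$ to $z:=\phi(\xi)$ by going to that last point and then following the ray, or by following the whole ray if $\xi^-=*$. As $c_1$ is small, one of the following cases occurs.

\smallskip
\noindent{\bf Case A.} The path starts in $X_4$ and has length at most $3c_1$. Then $\psi_w(\xi)$ is the intersection of the plaque of $y^0$ with $\Sigma_z$.

\smallskip
\noindent{\bf Case B.} The path lies in $U_3$, and $f$ is of the second kind if $\xi^-=*$. Write $z=e^{t\Lambda}z^0$. By \eqref{e:Sigma},
\begin{equation}\label{e:formula}
\psi_w(\xi)=e^{(t-m)\Lambda}y^0,\qquad m:=\sum_jp_j(z)\frac{\sigma_j}{\lambda_j},\qquad\sigma_j:=\log\frac{y^0_j}{z^0_j}.
\end{equation}
We use the principal logarithm if $\xi^-\in N$, and $\sigma_j=L_j(w_j-w_j^0)$ if $\xi^-=*$.

\begin{lemma}\label{L:shadow}
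If $|h_{\xi^-}|<1$, these formulas make sense on a neighborhood of $\xi$ which is independent of $w$. They define a smooth map $\psi_w$ into a leaf, with the following properties at $\xi$:
\begin{itemize}
\item[(i)] $\dist(\psi_w,\phi)\lesssim\eta$;
\item[(ii)] the Beltrami coefficient of $\psi_w$ is $O(\eta)$;
\item[(iii)] $d\psi_w$ and its inverse have norm at most $C$ for the Poincar\'e metrics.
\end{itemize}
\end{lemma}

\begin{proof}
In Case A we have $\dist(y^0,z^0)\lesssim1/S_0\lesssim\eta$, and we use Subsection \ref{SS:trans}. In Case B, Lemma \ref{L:P} (ii) gives
\begin{equation}\label{e:t}
s(z)+|t|\lesssim\min(s(z^0),s(z))\,S_0\,\eta.
\end{equation}
If $\xi^-\in N$, call $j$ {\it shallow} when $s_j(z^0)\leq S_0/2$, and put $M:=S_0/3$. If $\xi^-=*$, call $j$ shallow when $f_j$ has the first form, and put $M:=e^{4R}$. In both situations \eqref{e:t} gives $s(z)+|t|=o(M)$.

If $j$ is not shallow, then $s_j(z^0)\geq M$ and $s_j(y^0)\geq M$. So $j$ is not active at $z$ and does not occur in $m$. If $j$ is shallow, then $|h_{\xi^-}|<1$ shows that $\sigma_j$ is well defined, and by \eqref{e:t}
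$$|\sigma_j|\leq2s_j(z^0)/S_0\lesssim(s_j(z)+|t|)/S_0\lesssim s_j(z)\,\eta.$$
It follows that $|m|\lesssim s(z)\eta$ and $|dm|\lesssim\eta|dt|$. This proves (ii).

Let $y:=\psi_w(\xi)$. For shallow $j$,
\begin{equation}\label{e:yz}
y_j=z_j\exp(\sigma_j-\lambda_jm)=z_j\exp\big(O(s_j(z)\eta)\big).
\end{equation}
For the other $j$, both $|y_j|$ and $|z_j|$ are at most $e^{-M/2}$. This gives (i), and also $s(y)=(1+O(\eta))s(z)$. Assertion (iii) now follows from Lemma \ref{L:P} (i).
\end{proof}

Order $N$ by increasing $|\xi|_P$, and start with the ball $\{|h_*|<1\}$. At each step, Lemma \ref{L:shadow} defines the next $h_\xi$ as a holomorphic map on the current open set. We then restrict to the subset where the vector of all components defined so far has norm less than $1$. Let $W$ be the component of $w^0$ in the final open set. By induction, {\it ${\bf h}$ is a proper holomorphic embedding of $W$ into a Euclidean unit ball, and ${\bf h}(w^0)=0$.}

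The local formulas for $\psi_w$ agree on overlaps when $w$ is near $w^0$. By analytic continuation they agree for all $w\in W$. We obtain smooth maps $\psi_w:\Omega\to L_{f(w)}$, holomorphic in $w\in W$, which satisfy Lemma \ref{L:shadow} everywhere. The formula at $\xi=0$ joins $f(w)$ to $\psi_w(0)$ by a leafwise path of length $O(\eta(0))$. This path determines a lift $\Psi_w:\Omega\to\D$ with
$$\psi_w=\phi_{f(w)}\circ\Psi_w,\qquad|\Psi_w(0)|\lesssim e^{-(1-\kappa)R}.$$

\subsection{Comparison of the uniformizations}

\begin{lemma}\label{L:straight}
For $w\in W$, the map $\Psi_w$ is injective on $\D_{(1-5\kappa)R}$, and there is $\alpha\in\R$ such that
$$|\Psi_w(\xi)-e^{i\alpha}\xi|\leq e^{-(1-5\kappa)R}\qquad\text{on }\D_{(1-5\kappa)R}.$$
Consequently, $\dist_{(1-6\kappa)R}(x,f(w))\lesssim e^{-\kappa R}$.
\end{lemma}

\begin{proof}
Write $\Psi:=\Psi_w$ and $R_k:=(1-k\kappa)R$. Let $\mu$ be the Beltrami coefficient of $\Psi$, extended by $0$ outside $\Omega$. Then $|\mu(\xi)|\lesssim e^{-R_1}/(1-|\xi|)$ on $\Omega$.

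For $0\leq\tau\leq1$, let $F_\tau=\xi+O(1/\xi)$ be the quasiconformal homeomorphism of $\C$ with coefficient $\tau\mu$. By the Ahlfors--Bers variation formula \cite{AB}, $(\partial_\tau F_\tau)\circ F_\tau^{-1}$ is the Cauchy transform of a function $\nu_\tau$ with $|\nu_\tau|\circ F_\tau=|\mu|/(1-\tau^2|\mu|^2)$. As long as $|F_\tau-\id|\leq e^{-R_3}/2$, we get
$$|\partial_\tau F_\tau|\lesssim e^{-R_1}\sup_{\xi}\int_{1-|\zeta|\geq e^{-R}}\frac{dA(\zeta)}{(1-|\zeta|)|\zeta-\xi|}\lesssim R^2e^{-R_1}=o(e^{-R_3}).$$
By continuity in $\tau$, this proves that $|F_1-\id|\lesssim R^2e^{-R_1}$. So $g:=\Psi\circ F_1^{-1}$ is holomorphic on $\D_{R_3-1}$. After composing with an automorphism which is $O(R^2e^{-R_1})$-close to the identity, we may assume that $g(0)=0$.

Let $\rho$ be a large constant and suppose that $\D(\xi,\rho)\subset\Omega$. By Lemma \ref{L:shadow} (iii) and path lifting, $\Psi$ has an inverse branch on $\D(\Psi(\xi),\rho/C)$ sending the center to $\xi$. This gives a holomorphic inverse branch of $g$ with values in $\D$. By the Schwarz lemma, the Poincar\'e norm of $dg$ at $F_1(\xi)$ is at least $r_{\rho/C}$, which exceeds $1-\kappa/2$ if $\rho$ is large.

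We lift paths again with this better constant, and obtain an inverse branch of $g$ on $\D_{R_4}$ fixing $0$. The Schwarz lemma for $g$ and for this branch gives
$$r_{R_4}\leq|g(\xi)/\xi|\leq1/r_{R_3-1}\qquad\text{on }\D_{R_4-1},$$
and $g$ is injective there. So $\log|g(\xi)/\xi|=O(e^{-R_4})$ on this disc. Its harmonic conjugate oscillates by $O(Re^{-R_4})$ on $\D_{R_4-2}$. The first assertion follows.

On $\D_{R_6}$ we deduce that $\dist_P(\Psi(\xi),e^{i\alpha}\xi)\lesssim e^{-\kappa R}$. The last assertion follows from this, Lemma \ref{L:shadow} (i) and the inequality $\omega\leq Cg_P$.
\end{proof}

\subsection{The volume count}

\begin{lemma}\label{L:dh}
There is $C_1$ such that ${\bf h}^*\beta\leq e^{(2+C_1\kappa)R}(\beta+f^*I_{2R})$ at every $w\in W$ for which $f(w)$ is typical.
\end{lemma}

\begin{proof}
Let $\xi\in N$ and $v\in\C^n$, and write $H:=\Hc_{f(w)}(\cdot)\,df(v)$. The derivative of $y=\psi_w(\xi)$ in the direction $v$ is tangent to $\Sigma_{\phi(\xi)}$ and represents $H(\Psi_w(\xi))$.

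If $\phi(\xi)\in U_3$, then $|y_j|\leq2b_j$, and so $|y_j|s_j(y)^{1+\kappa/2}\lesssim b_j|\log b_j|\,S^{\kappa/2}$. For both forms of $h_\xi$, Subsection \ref{SS:trans} and \eqref{e:local} therefore give
$$|dh_\xi(v)|^2\lesssim S(\xi)^{2+\kappa}\int_{\D(\Psi_w(\xi),1)}\|H\|_\kappa^2\,g_P.$$
Each point of $\Omega$ is within $3\kappa R$ of $\overline\D_{(1-6\kappa)R}$. By Lemma \ref{L:straight} and Lemma \ref{L:shadow} (iii), $\dist_P(\Psi_w(\xi),e^{i\alpha}\xi)\leq C\kappa R$ on $\Omega$. Hence the discs of integration lie in $\D_{2R}$ and overlap at most $e^{C\kappa R}$ times. On each of them $S(\xi)^2g_P\leq e^{(2+C\kappa)R}dA$. It remains to sum over $\xi$ and to add the term of $h_*$.
\end{proof}

Since ${\bf h}$ is proper, we obtain the following criterion, which will be used in Section \ref{S:lower}.

\begin{corollary}\label{C:path}
Let $(w_\tau)_{0\leq\tau\leq1}$ be a piecewise smooth path starting at $w^0$ such that $x_\tau:=f(w_\tau)$ is typical for almost every $\tau$. The path stays in $W$ provided that
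$$\int_0^1\big(|\dot w_\tau|^2+I_{2R}(x_\tau,\dot x_\tau)\big)d\tau<e^{-(2+C_1\kappa)R}.$$
\end{corollary}

\noindent{\bf End of the proof of assertion (ii) of Theorem \ref{T:main}.}
The set ${\bf h}(W)$ is a closed $n$-dimensional submanifold of a unit ball, passing through its center. By Lelong's inequality, its volume is at least that of the unit ball of $\C^n$, whatever the ambient dimension. Lemma \ref{L:dh} then gives
$$\int_W(\beta+f^*I_{2R})^n\gtrsim e^{-n(2+C_1\kappa)R}.$$
By Proposition \ref{P:energy}, the same integral over $\frac34\D^n\supset W$ is $O(e^{2n\kappa R})$.

Fix $\epsilon>0$ and consider a set which is $\epsilon$-separated for $\dist_{(1-6\kappa)R}$. If $s(x)>e^{2R}$, then by Lemma \ref{L:P} (ii) the whole of $\phi_x(\D_R)$ is close to one singular point. So our set contains at most $\#E$ such points.

Each remaining point is $f(w^0)$ for an admissible pair, where $f$ is one of $O(R^n)$ charts. By Lemma \ref{L:straight}, the domains $W$ attached to distinct points in the same chart are disjoint. Therefore
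$$N((1-6\kappa)R,\epsilon)\lesssim R^ne^{(2n+C\kappa)R}.$$
Letting $R\to\infty$ and then $\kappa\to0$, we obtain $h(\Fc)\leq2n$. \hfill$\square$

\section{Proof of the third part of the Main Theorem}\label{S:lower}

In this section $E\neq\varnothing$ and all singular points are hyperbolic.

\subsection{Separation inside a leaf}

By Lemma \ref{L:P} (i), there are small constants $c_2,c_3>0$ such that
\begin{equation}\label{e:inj}
\phi_x(\xi)\in X_4\ \text{ and }\ \dist_P(\xi,\xi')=c_2\quad\Longrightarrow\quad\dist(\phi_x(\xi),\phi_x(\xi'))>c_3.
\end{equation}

\begin{lemma}\label{L:leaf}
Let $x\in X_4$.
\begin{itemize}
\item[(i)] Every $\xi\in\phi_x^{-1}(X_4)$ is joined to $0$ by a path in $\phi_x^{-1}(X_4)\cap\D_{C(1+|\xi|_P)}$.
\item[(ii)] There is $c_4>0$ with the following property for large $\rho$. If $g\in{\rm Aut}(\D)$ satisfies $|g(0)|_P<c_2$ and $\dist(\phi_x\circ g,\phi_x)\leq c_3$ on $\D_\rho$, then $\dist_P(g(\xi),\xi)\leq e^{-c_4\rho}$ on $\D_{c_4\rho}$.
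\end{itemize}
\end{lemma}

\begin{proof}
(i) Each passage of $\phi_x([0,\xi])$ through $U_4$ joins two boundary points $t_0,t_1$ of a convex polygon $\Pi=\{t:e^{t\Lambda}z\in U_4\}$. By Lemma \ref{L:P} (ii), $|t_1-t_0|\leq Ce^{2|\xi|_P}$.

By hyperbolicity, the sides of $\Pi$ have fixed, pairwise non-parallel directions. So $t_0$ and $t_1$ are joined by an arc of $\partial\Pi$ of length at most $C|t_1-t_0|$, made of at most $n$ segments. Each segment $I\subset\partial\Pi$ is the base of an isosceles triangle in $\overline\Pi$ with fixed base angles. By Lemma \ref{L:P} (i), any two points of $I$ are joined in this triangle by a path of Poincar\'e length at most $C\log(2+|I|)$. Replace each passage by the boundary arc. As $\overline\Pi$ is convex, the homotopy class does not change.

(ii) By \eqref{e:inj}, the function $D(\xi):=\dist_P(g(\xi),\xi)$ omits the value $c_2$ on $\phi_x^{-1}(X_4)\cap\D_\rho$. By (i), $D<c_2$ on $\phi_x^{-1}(X_4)\cap\D_{2\rho'}$, where $\rho':=\rho/(3C)$.

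By Lemma \ref{L:P} (iii) and (iv), nine tenths of the circle $\partial\D_{\rho'}$ lie within $C\log\rho'$ of $\phi_x^{-1}(X_4)$. At these points $D\leq C\log\rho'$, and hence $|g(\xi)-\xi|\leq(\rho')^Ce^{-\rho'}$. Choose three of them with mutual Euclidean distances bounded below. A M\"obius map depends smoothly on its values at three such points, so $|g-\id|\leq C(\rho')^Ce^{-\rho'}$ on $\D$. The assertion follows.
\end{proof}

\subsection{Separation near a singular point}

Fix a singular point. For large $L$, consider the chart of the second kind
$$f_L(w):=\Big(\exp\big(-L|\lambda_j|(1-w_j/2)\big)\Big)_{1\leq j\leq n}$$
and the polygons
$$\Pi_w:=\big\{t\in\C:\ {\rm Re}(\lambda_jt)<|\lambda_j|(1-{\rm Re}\,w_j/2)\ \text{ for all }j\big\}.$$
The lines bounding $\Pi_0$ touch the unit circle at $n$ distinct points. So there is a closed ball $B_0\subset\frac12\D^n$ centered at $0$ such that $\Pi_w$ has $n$ sides for all $w\in B_0$.

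By Proposition \ref{P:energy}, the trace of $f_L^*J$ is bounded in $L^1(\frac34\D^n)$ independently of $L$. Hence its Hardy--Littlewood maximal function is $O(1)$, uniformly in $L$, on a set $K_L\subset B_0$ of positive measure.

Let $w,w'\in K_L$ with $\delta:=|w-w'|$ small. Join them by two segments through a point of the ball of center $w$ and radius $\delta$, and average over this point. We find a path $(w_\tau)$ from $w$ to $w'$ such that $x_\tau:=f_L(w_\tau)$ is typical for almost every $\tau$ and, uniformly in $L$,
\begin{equation}\label{e:path}
\int_0^1\big(|\dot w_\tau|^2+J(x_\tau,\dot x_\tau)\big)d\tau\lesssim\delta^2.
\end{equation}

\begin{proposition}\label{P:sep}
There is $C_2$ such that, for every small $\kappa$, there exist $L,\epsilon_0,\delta_0>0$ with the following property. If $w,w'\in K_L$ and $|w-w'|=e^{-T}\leq\delta_0$, then
$$\dist_{(1+C_2\kappa)T}(f_L(w),f_L(w'))\geq\epsilon_0.$$
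\end{proposition}

\begin{proof}
The constant $C_2$ will be fixed in Step 2. Suppose that the statement fails for some small $\kappa$. We then have a sequence of counterexamples with $L\to\infty$, in which $\epsilon_0$ and $\delta=e^{-T}$ tend to $0$ as fast as we wish in terms of $L$. All limits below are taken along this sequence or a subsequence. Put $x:=f_L(w)$ and $y:=f_L(w')$, and rotate $\phi_y$ so that
\begin{equation}\label{e:Bowen}
\dist(\phi_x,\phi_y)\leq\epsilon_0\qquad\text{on }\D_{(1+C_2\kappa)T}.
\end{equation}

Take $R:=(1-(C_1+5)\kappa)T$. Since $I_{2R}\leq e^{4\kappa R}J$, the path \eqref{e:path} satisfies the hypothesis of Corollary \ref{C:path} for the pair $(f_L,w)$. We obtain maps $\psi_\tau=\phi_{x_\tau}\circ\Psi_\tau$. Put
$$R_0:=(1-5\kappa)R,\qquad q:=T-R_0\in[\kappa T,C\kappa T].$$
Lemma \ref{L:straight} gives $|\Psi_\tau(\xi)-e^{i\alpha_\tau}\xi|\leq e^{-R_0}$ on $\D_{R_0}$. For $\tau<1$ we rotate $\phi_{x_\tau}$ so that $\alpha_\tau=0$. Write $\Psi:=\Psi_1$, $\alpha:=\alpha_1\in[-\pi,\pi]$, and
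$$V:=(\Psi-\id)/\delta.$$

\noindent{\bf Step 1:} {\it We have $|V|\lesssim e^q$ on $\D_{R_0}$.}

It suffices to show that $|\alpha|\lesssim e^{-R_0}$. By \eqref{e:Bowen} and Lemma \ref{L:shadow} (i),
$$\dist(\phi_x(e^{i\alpha}\xi),\phi_x(\xi))\leq\epsilon_0+O(e^{|\xi|_P-R_0})\qquad\text{on }\D_{R_0-1}.$$
Since $|\phi_x'(0)|$ is bounded below in terms of $L$, Cauchy's estimate shows that $\alpha\to0$ as fast as we wish.

By Lemma \ref{L:P} (iii)--(iv) and Lemma \ref{L:leaf} (i), the set $\phi_x^{-1}(X_4)$ is connected, is not relatively compact in $\D$, and meets $\D_{C\log L}$. So it meets every circle $\partial\D_\rho$ with $\rho\geq C\log L$. On the first of these circles, the rotation by $\alpha$ moves points by $o(1)$. By \eqref{e:inj}, this displacement cannot reach $c_2$ before $\rho=R_0-O(1)$. This gives the bound on $\alpha$.

\smallskip
\noindent{\bf Step 2:} {\it There is a constant $A\geq1$ such that the mean of $|V|$ on the circle $\Gamma:=\partial\D_{R'}$ tends to $0$, where $R':=R_0-Aq$.}

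By Step 1, we may discard subsets of $\Gamma$ of normalized measure $o(e^{-q})$. By Lemma \ref{L:P} (iv), we may thus assume that $s(\phi_x(\xi))\leq e^{2q}$. Lemma \ref{L:P} (iii) then gives $\xi'\in\phi_x^{-1}(X_4)$ with $\dist_P(\xi,\xi')\leq(A-1)q$, for a constant $A$ depending only on $\Fc$. In particular $\xi'\in\overline\D_{R_0-q}$.

Put $\rho:=A'q$, where $A'$ is a large constant depending only on $\Fc$. Choose $C_2$ so that $R_0+\rho\leq(1+C_2\kappa)T$. Consider
$$e(\xi):=\int_0^1\int_{\D(\xi,3\rho)}\|\Hc_{x_\tau}\dot x_\tau\|_\kappa^2\,g_P\,d\tau.$$
The proportion of $\Gamma$ within distance $3\rho$ of a given point is $O(e^{3\rho-R'})$. By \eqref{e:path}, the mean of $e$ on $\Gamma$ is therefore
$$\lesssim e^{3\rho-R'}e^{(2+2\kappa)(R'+3\rho)}\delta^2\leq e^{-T+C\kappa T}.$$
As $\kappa$ is small, we may also assume that $e(\xi)\leq e^{-T/2}$.

For such $\xi$ we apply Section \ref{S:upper} a second time, centered at $\xi'$. The path $z_\tau:=\psi_\tau(\xi')$ starts at $\phi_x(\xi')\in X_4$ and lies in the transversal at that point. Its velocity represents $\Hc_{x_\tau}(\Psi_\tau(\xi'))\dot x_\tau$, and $\dist_P(\Psi_\tau(\xi'),\xi')=o(1)$. By \eqref{e:local} and the multiplicativity of the holonomy,
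$$\int_0^1\big(|\dot z_\tau|^2+I_{2\rho}(z_\tau,\dot z_\tau)\big)d\tau\lesssim e(\xi)\leq e^{-T/2}.$$
For small $\kappa$, Corollary \ref{C:path} therefore applies to this path in a chart of the first kind, with $\rho$ in place of $R$.

Transport the resulting maps by an automorphism of $\D$ sending $0$ to $\xi'$. They coincide with $\psi_\tau$ on the geodesic segment $[\xi',\xi]$, because both families are analytic continuations of the same holonomy germs along the same path. Lemmas \ref{L:shadow} and \ref{L:straight} now give $g\in{\rm Aut}(\D)$ with $g(\xi')=\Psi(\xi')$ such that
$$\dist_P(\Psi(\xi),g(\xi))\lesssim e^{-\rho/3}\qquad\text{and}\qquad\dist(\phi_y\circ g,\phi_x)=o(1)\ \text{ on }\D(\xi',\rho/2).$$
By \eqref{e:Bowen}, we also have $\dist(\phi_x\circ g,\phi_x)=o(1)$ on this disc. Lemma \ref{L:leaf} (ii), centered at $\xi'$, yields $\dist_P(g(\xi),\xi)\leq e^{-c_4\rho/2}$ if $A'$ is large. Hence, for some $c>0$,
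$$|V(\xi)|\lesssim e^{T-R'-c\rho}=e^{(A+1-cA')q}.$$
This tends to $0$ if $A'$ is large enough.

\smallskip
\noindent{\bf Step 3:} {\it The function $\nu:={\bf 1}_{\D_{R'}}\,\partial V/\partial\bar\xi$ is bounded in $L^{3/2}(\C)$.}

Let $\mu$ be the Beltrami coefficient of $\Psi$. We claim that
\begin{equation}\label{e:mu}
|\mu(\xi)|\lesssim\int_0^1\|\Hc_{x_\tau}(\Psi_\tau(\xi))\dot x_\tau\|_\kappa\,d\tau.
\end{equation}
If $\phi_x(\xi)\in X_5$, this follows from Subsection \ref{SS:trans}, since $|\mu(\xi)|\lesssim\dist(\psi_1(\xi),\psi_0(\xi))$.

Otherwise we use \eqref{e:formula}. As $\sum dp_j=0$, we have $|\mu|\lesssim s^{-1}\max|\sigma_j/\lambda_j-\sigma_k/\lambda_k|$, the maximum being taken over active $j$ and $k$. This difference is the integral along $\tau\mapsto\psi_\tau(\xi)$ of the form
$$\frac{dz_j}{\lambda_jz_j}-\frac{dz_k}{\lambda_kz_k}.$$
The form vanishes on leaves, and its $\omega_\kappa$-norm along this path is $O(s)$ by \eqref{e:yz}. This proves \eqref{e:mu}.

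On $\D_{R'}$ each $\Psi_\tau$ is injective, has bounded distortion, and moves points by $o(1)$ for $\dist_P$. Changing variables in \eqref{e:mu} and using \eqref{e:path}, we get
$$\int_{\D_{R'}}|\mu|^2e^{-2\kappa|\xi|_P}dA\lesssim\delta^2.$$
Since $|\nu|\lesssim|\mu|/\delta$, H\"older's inequality completes the step.

\smallskip
\noindent{\bf Step 4:} {\it Passage to the limit.}

We may assume that $\nu\to\nu_\infty$ weakly in $L^{3/2}$ and that $w\to w_\infty\in B_0$. We may also assume that
$$\frac{|\lambda_j|(w_j'-w_j)}{2\lambda_j\delta}\longrightarrow a_j,\qquad\text{where }(a_1,\ldots,a_n)\neq0.$$
Let $V_\infty$ be the Cauchy transform of $\nu_\infty$. On compact subsets of $\D$ we have $s\circ\phi_x\approx L$, so \eqref{e:formula} shows that $\nu$ is locally uniformly bounded there. By the Cauchy--Pompeiu formula and Step 2, $V\to V_\infty$ locally uniformly in $\D$, and $V_\infty=0$ outside $\overline\D$.

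On $\D_{c\log L}$ write $\phi_x=e^{Lt_x\Lambda}x$ and $\phi_y=e^{Lt_y\Lambda}y$, with $t_x(0)=t_y(0)=0$. The polygons $\{t:e^{Lt\Lambda}x\in U_4\}$ converge to $\Pi:=\Pi_{w_\infty}$. Each of them maps to $\D$ by the lift of $t\mapsto e^{Lt\Lambda}x$, and this map is inverse to $t_x$ near $0$. By Montel's theorem, we may assume that $t_x$ converges to a biholomorphism $\Theta:\D\to\Pi$.

Formula \eqref{e:formula} reads $t_y\circ\Psi=t_x-m/L$. In particular $t_y\to\Theta$. The $p_j$ depend only on the ratios of the $s_k$, so $p_j\circ\phi_x$ converges to a function $p_j^\infty$, and $m/(L\delta)\to\sum p_j^\infty a_j$. It follows that the holomorphic functions $(t_x-t_y)/\delta$ converge locally uniformly to a holomorphic function $G$, with
\begin{equation}\label{e:limit}
G(0)=0\qquad\text{and}\qquad V_\infty\,\Theta'=G-\sum_jp_j^\infty a_j\quad\text{on }\D.
\end{equation}

Fix $j$ and an interior point of the $j$-th side of $\Pi$. By Schwarz reflection it corresponds to a point of $\partial\D$. There is a small disc $O$ centered at that point such that $p_j^\infty=1$ on $O\cap\D$. By \eqref{e:limit}, $\nu_\infty=0$ almost everywhere on $O$. So $V_\infty$ is holomorphic on $O$. It vanishes outside $\overline\D$, and hence on all of $O$.

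Therefore $G=a_j$ on $O\cap\D$, and so on $\D$. Since $G(0)=0$, we get $a_j=0$ for every $j$. This is a contradiction.
\end{proof}

\noindent{\bf End of the proof of assertion (iii) of Theorem \ref{T:main}.}
Take $L,\epsilon_0,\delta_0$ from Proposition \ref{P:sep}, and a subset of $K_L$ of positive measure and diameter at most $\delta_0$. For large $T$ this subset contains at least a constant times $e^{2nT}$ points at mutual distances at least $e^{-T}$. Their images are $\epsilon_0$-separated for $\dist_{(1+C_2\kappa)T}$. Hence $h(\Fc)\geq2n/(1+C_2\kappa)$. Let $\kappa\to0$ and use assertion (ii). \hfill$\square$

\section{Positive expansion rates and concluding remarks}\label{S:last}

In this section $C$ and $c$ are absolute constants, $|\cdot|$ is the Euclidean norm, and $\|\cdot\|_2$ is the Hilbert--Schmidt norm. Put $m:=\lfloor(n-1)/2\rfloor$ and $D:=m(n-1-m)$.

A {\it configuration} consists of orthonormal vectors $x,e\in\C^{n+1}$ and an $m$-dimensional subspace $V_0\subset\{x,e\}^\perp$. Let $P^\perp$ be the orthogonal projection with kernel $V:=\C x\oplus\C e\oplus V_0$. For a homogeneous vector field $Z$ of degree $d$, put $A:=Z'(x)$, $B:=Z''(x)(e,\cdot)$ and
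$$\Phi:=\frac{\|P^\perp A|_{V_0}\|_2^2}{d}+\frac{\|P^\perp B|_{V_0}\|_2^2}{d(d-1)}.$$
The next lemma says that $A$ and $B$ never have a common almost invariant subspace of this type.

\begin{lemma}\label{L:random}
Fix $d\geq2$. With probability tending to $1$ as $n\to\infty$, the following open conditions hold:
\begin{itemize}
\item[(i)] $|Z^{(j)}(x)(u_1,\ldots,u_j)|^2<Cd^jn\log d$ for $j=0,1,2$, all unit $x$ and all unit $u_i\perp x$;
\item[(ii)] $\Phi>cD/\log d$ for every configuration.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The scalar product of the vector in (i) with a fixed unit vector is Gaussian, with variance at most $2d^j$. Nets of mesh $cd^{-3}$ for all the unit vectors involved have at most $e^{Cn\log d}$ elements. A union bound gives the estimate on these nets. Bernstein's inequality $\|Z^{(j)}\|\leq d^j\sup|Z|$ on the unit ball extends it everywhere, first for $j=0$ and then for $j=1,2$.

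(ii) By unitary invariance, for a fixed configuration $\Phi$ is the sum of the squared moduli of $2D$ independent standard complex Gaussians. So $\Phi\leq9\alpha^2D$ has probability at most $(C\alpha^2)^{2D}$.

For fixed $(x,e)$, the Grassmannian of the $V_0$ has an $\epsilon$-net for the operator norm with at most $(C/\epsilon)^{2D}$ elements \cite{Szarek}. Under (i), moving $V_0$ by $\epsilon$ changes $\sqrt\Phi$ by at most $C\epsilon n\sqrt{\log d}$. This is at most $\alpha\sqrt D$ for $\epsilon=c\alpha/\sqrt{\log d}$.

Likewise, moving the whole configuration by a unitary map close to the identity changes $\sqrt\Phi$ by at most $\alpha\sqrt D$. The required closeness depends only on $d$ and $\alpha$. So it suffices to consider $e^{O(n)}$ pairs $(x,e)$, where the implicit constant depends on $d$ and $\alpha$.

Hence the probability that (i) holds and $\Phi\leq\alpha^2D$ somewhere is at most $e^{O(n)}(C\alpha\sqrt{\log d})^{2D}$. This tends to $0$ when $\alpha$ is a small multiple of $(\log d)^{-1/2}$.
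\end{proof}

\noindent{\bf Proof of Theorem \ref{T:positive}.}
Let $Z$ satisfy Lemma \ref{L:random} and define a foliation with non-degenerate singularities. The latter is a nonempty Zariski open condition, and it implies that the leaves are hyperbolic \cite{Glutsyuk,Neto}.

Lift the universal covering of a leaf to a solution $x(t)$ of $\dot x=Z(x)$, where $t$ is a locally injective holomorphic function on $\D$. The vectors $Z$ and $x+(d-1)tZ$ solve the variational equation $\dot v=Av$. Choose $m$ further solutions $v_1,\ldots,v_m$ such that the $m+2$ solutions are independent. Let $V(t)$ be their span and $P$ the orthogonal projection onto it. Put
$$G:=|x\wedge Z\wedge v_1\wedge\cdots\wedge v_m|^2,\qquad Q:=P^\perp AP=\partial_tP.$$
With $\Delta:=\partial_t\partial_{\bar t}$, define
$$a:=\Delta\log G=\|Q\|_2^2,\qquad b:=\Delta\log|x|^2.$$
The function $\hat a:=a\,|x|^{-2(d-1)}$ is bounded.

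We estimate $\Delta\hat a$ from below. By homogeneity it suffices to do so where $|x|=1$. There $Z=\langle Z,x\rangle x+\sqrt b\,e$ for a unit vector $e\perp x$, and $V$ defines a configuration. By Lemma \ref{L:random} (i), the number $K:=Cnd\log d$ bounds $db$ and $\|A|_{x^\perp}\|^2$. It also bounds $\|Q\|^2$, since $Qx=0$.

Now $Q$ is a holomorphic section of ${\rm Hom}(V,\C^{n+1}/V)$. For the natural metric multiplied by $|x|^{-2(d-1)}$, this bundle has curvature at most $2\|Q\|^2+(d-1)b\leq3K$. By Euler's identity, $\dot A=(d-1)\langle Z,x\rangle A+\sqrt b\,B$. So the covariant derivative of $Q$ is
$$\nabla Q=\sqrt b\,P^\perp BP-QAP+P^\perp AQ.$$
Restrict this identity to $V_0$. The Bochner formula gives
$$\Delta\hat a\geq\|\nabla Q\|_2^2-3Ka\geq\tfrac12b\,\|P^\perp B|_{V_0}\|_2^2-7Ka\geq\tfrac12d(d-1)\Phi\,b-8Ka.$$
By Lemma \ref{L:random} (ii), the function
$$\log G+\frac{\hat a}{8K}-M\log|x|^2,\qquad M:=\frac{c\,nd}{(\log d)^2},$$
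is therefore subharmonic on $\D$.

In the rest of the proof, the terms $O(1)$ do not depend on $R$. The Fubini--Study length of the normal vector defined by $v_j$ is $\dist(v_j,\C x+\C Z)/|x|$. Hence
$$\log G\leq2m\log\|\Hc\|+(m+d+1)\log|x|^2+O(1).$$
The flow of $Z$ through $x$ exists for a time at least a constant multiple of $|x|^{1-d}$. By the Schwarz lemma,
$$(d-1)\log|x|+\log|t'|\geq|\xi|_P-O(1).$$
Since $\log|t'|$ is harmonic, the mean of $\log|x|^2$ on $\partial\D_R$ is at least $2R/(d-1)-O(1)$.

For $d\geq d_0$ and $n\geq d$ we have $m+d+1\leq M/2$. Taking means on $\partial\D_R$, we conclude that the mean of $2m\log\|\Hc\|$ is at least $MR/(d-1)-O(1)$. Dividing by $2mR$ completes the proof. \hfill$\square$

\begin{remark}\rm
The constant $1/2$ has a geometric model. Foliate the unit ball of $\C^2$ by parallel discs, and measure normal vectors with the Bergman metric. Along a geodesic ray of the central disc, the holonomy grows like $e^{R/2}$. This model is not compact, and we do not claim that $1/2$ is attained under the hypotheses of Theorem \ref{T:main}. We close with three questions.

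\smallskip
\noindent{\bf Question 1.} Is the bound $1/2$ strict for generic foliations of $\P^n$?

\noindent{\bf Question 2.} Does the positivity in Theorem \ref{T:positive} occur on an open set of foliations of $\P^3$?

\noindent{\bf Question 3.} Does Theorem \ref{T:main} remain true for non-degenerate singularities which are not linearizable, or without the assumption $H^1(X,K_\Fc)=0$?
\end{remark}

\begin{thebibliography}{99}

\bibitem{AB} L. Ahlfors and L. Bers, Riemann's mapping theorem for variable metrics, {\it Ann. of Math.} {\bf 72} (1960), 385--404.

\bibitem{Bacher} F. Bacher, Finiteness of hyperbolic entropy for holomorphic foliations with non-degenerate singularities, arXiv:2311.17236.

\bibitem{Be1} B. Berndtsson, Subharmonicity properties of the Bergman kernel and some other functions associated to pseudoconvex domains, {\it Ann. Inst. Fourier} {\bf 56} (2006), 1633--1662.

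\bibitem{Be2} B. Berndtsson, Curvature of vector bundles associated to holomorphic fibrations, {\it Ann. of Math.} {\bf 169} (2009), 531--560.

\bibitem{Blocki} Z. B\l ocki, Suita conjecture and the Ohsawa--Takegoshi extension theorem, {\it Invent. Math.} {\bf 193} (2013), 149--158.

\bibitem{Brunella} M. Brunella, Uniformisation of foliations by curves, in {\it Holomorphic Dynamical Systems}, Lecture Notes in Math. {\bf 1998}, Springer, 2010; arXiv:0802.4432.

\bibitem{DNS1} T.-C. Dinh, V.-A. Nguy\^en and N. Sibony, Entropy for hyperbolic Riemann surface laminations I, in {\it Frontiers in Complex Dynamics}, Princeton Univ. Press, 2014; arXiv:1105.2307.

\bibitem{DNS2} T.-C. Dinh, V.-A. Nguy\^en and N. Sibony, Entropy for hyperbolic Riemann surface laminations II, in {\it Frontiers in Complex Dynamics}, Princeton Univ. Press, 2014; arXiv:1109.4489.

\bibitem{GN} S. Gehlawat and V.-A. Nguy\^en, Generic singularities of holomorphic foliations by curves on $\P^n$, arXiv:2409.06052.

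\bibitem{Glutsyuk} A. Glutsyuk, Hyperbolicity of the leaves of a generic one-dimensional holomorphic foliation on a nonsingular projective algebraic variety, {\it Proc. Steklov Inst. Math.} {\bf 213} (1996).

\bibitem{Gromov} M. Gromov, On the entropy of holomorphic maps, {\it Enseign. Math.} {\bf 49} (2003), 217--235.

\bibitem{GZ} Q. Guan and X. Zhou, A solution of an $L^2$ extension problem with an optimal estimate and applications, {\it Ann. of Math.} {\bf 181} (2015), 1139--1208.

\bibitem{Il} Yu. S. Ilyashenko, Covering manifolds for analytic families of leaves of foliations by analytic curves, {\it Topol. Methods Nonlinear Anal.} {\bf 11} (1998), 361--373.

\bibitem{Neto} A. Lins Neto, Simultaneous uniformization for the leaves of projective foliations by curves, {\it Bol. Soc. Brasil. Mat.} {\bf 25} (1994), 181--206.

\bibitem{MY} F. Maitani and H. Yamaguchi, Variation of Bergman metrics on Riemann surfaces, {\it Math. Ann.} {\bf 330} (2004), 477--489.

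\bibitem{N0} V.-A. Nguy\^en, Geometric characterization of Lyapunov exponents for Riemann surface laminations, {\it J. Geom. Anal.} {\bf 30} (2020).

\bibitem{N1} V.-A. Nguy\^en, Singular holomorphic foliations by curves I: integrability of holonomy cocycle in dimension 2, {\it Invent. Math.} {\bf 212} (2018), 531--618.

\bibitem{N2} V.-A. Nguy\^en, Singular holomorphic foliations by curves II: negative Lyapunov exponent, arXiv:1812.10125.

\bibitem{Szarek} S. Szarek, Metric entropy of homogeneous spaces, {\it Banach Center Publ.} {\bf 43} (1998), 395--410.

\end{thebibliography}

\end{document}
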